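# Irreducibility characterizes Lyapunov spectrum rigidity of hyperbolic toral automorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a hyperbolic toral automorphism is locally Lyapunov spectrum rigid if and only if it is irreducible. No condition on the multiplicities of the exponents is needed. For simple spectrum we prove a global theorem in every dimension: a volume-preserving Anosov diffeomorphism with a dominated splitting into lines, and with the exponents of its irreducible linear part, is smoothly conjugate to that linear part.

## 1. Introduction

Let $L\in GL(d,\mathbb Z)$ be hyperbolic. It is *irreducible* if its characteristic polynomial is irreducible over $\mathbb Q$. We write $C^{1+}$ for "$C^1$ with Hölder derivative". If $f$ is an Anosov diffeomorphism of $\mathbb T^d$ homotopic to $L$, the Franks–Manning theorem gives a bi-Hölder homeomorphism $h$, homotopic to the identity, with $f\circ h=h\circ L$.

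We say that $f$ **has the exponents of $L$** if the Lyapunov exponents of its measure of maximal entropy $h_*\mathrm{Leb}$, counted with multiplicity, equal those of $L$. This holds whenever $f$ is $C^{1+}$ and preserves a volume whose exponents are those of $L$, because that volume then has maximal entropy by Pesin's formula.

### Previous results

* Saghin and Yang [SY] proved that a volume-preserving $C^2$ diffeomorphism that is $C^1$-close to $L$ and has the same exponents is $C^{1+}$ conjugate to $L$, provided $L$ is irreducible with real eigenvalues of distinct moduli. Closeness can be replaced by an isotopy to $L$ through maps with a dominated splitting into lines. For $d=3$ they need only that $f$ is Anosov and partially hyperbolic.
* Gogolev, Kalinin and Sadovskaya [GKS2] extended the local theorem to irreducible $L$ with no three eigenvalues of the same modulus and no pairs $\pm\lambda$ or $\pm i\lambda$ with $\lambda$ real. To my knowledge this is the best previous result on tori. DeWitt [D] treated nilmanifolds with simple spectrum.
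* Under the stronger hypothesis that $D_pf^n$ is *conjugate* to $L^n$ whenever $f^np=p$, Wang [W] recently proved global rigidity for all irreducible $L$. See also [GKS1, DG, KS2].
* Kalinin, Sadovskaya and Wang [KSW] proved that if $L$ is irreducible and $f$ is $C^\infty$, then a $C^1$ conjugacy is $C^\infty$.

### New results

**Theorem A.** *Let $L$ be hyperbolic and $\alpha\in(0,1]$.*

1. *If $L$ is irreducible, there is $\delta_0>0$ with the following property. Let $f$ be a $C^{1+\alpha}$ Anosov diffeomorphism homotopic to $L$ whose ordered exponents at every periodic orbit are within $\delta_0$ of those of $L$. (This is automatic if $f$ is $C^1$-close to $L$.) If $f$ has the exponents of $L$, then $h$ is a $C^{1+}$ diffeomorphism.*
2. *If $L$ is reducible, there are analytic volume-preserving diffeomorphisms, arbitrarily $C^\infty$-close to $L$, that have the exponents of $L$ and are not $C^1$ conjugate to $L$.*

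Part 1 removes all the spectral restrictions of [SY, GKS2]. For example, it applies to the companion matrix of $t^{2k}-4t^k+1$, whose two exponents each have multiplicity $k$. Part 2 is a general form of de la Llave's example [L] and shows that part 1 is sharp.

We also strengthen the theorem of [W]: only the moduli of the periodic eigenvalues matter.

**Corollary.** *Let $f$ be a $C^{1+}$ Anosov diffeomorphism homotopic to an irreducible $L$. Suppose that whenever $f^np=p$, the eigenvalues of $D_pf^n$ and $L^n$ have the same moduli, with multiplicity. Then $h$ is a $C^{1+}$ diffeomorphism.*

For simple spectrum we need no closeness, isotopy or bound on periodic exponents.

**Theorem B.** *Let $f$ be a $C^{1+}$ Anosov diffeomorphism of $\mathbb T^d$, homotopic to an irreducible $L$, with a dominated splitting into line bundles. If $f$ has the exponents of $L$, then $h$ is a $C^{1+}$ diffeomorphism.*

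Theorems A and B are the main results. We also give a short proof of the derived-from-Anosov conjecture stated at the end of the arXiv version of [SY].

**Theorem C.** *Let $f$ be a $C^{1+}$ partially hyperbolic diffeomorphism of $\mathbb T^3$ that preserves a smooth volume and is homotopic to a hyperbolic $L$. If its three average exponents equal those of $L$, then $f$ is $C^{1+}$ conjugate to $L$.*

By [KSW], all these conjugacies are $C^\infty$ when $f$ is $C^\infty$.

### Method and credit

The induction from slow to fast directions comes from [G, GKS1]. The principle that equal exponents force a constant Jacobian comes from [SY], following Ledrappier. Continuous amenable reduction [KS1] was applied to this problem in [GKS2]. Starting from a conformal subbundle and then using irreducibility is also the plan of [W], where it is carried out with periodic data and Fourier analysis. Transporting leafwise structures by a dense family of holonomies appears in [GKS3].

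Our proof shows, for several structures of $f$, that their preimages under $h$ are invariant under all translations of the torus. We apply this to slow curves, to a conformal subfoliation and its metric, and to the affine structure on leaves.

## 2. Setup

Until Section 7, $L$ is irreducible, and hence diagonalizable over $\mathbb C$. Let $E^u=E_1\oplus\dots\oplus E_l$ be the splitting by moduli of eigenvalues $1<\rho_1<\dots<\rho_l$, and split $E^s$ likewise. Choose a Euclidean norm in which these subspaces are orthogonal and $L$ is conformal on each. Fix $\theta<1$ bounding $\|L|_{E^s}\|$ and $\|L^{-1}|_{E^u}\|$.

Lift $h$ and $f$ to $\mathbb R^d$ so that $fh=hL$. Then $h-\mathrm{id}$ is bounded, and $h^{\pm1}$ are uniformly continuous. *Periodic* means $q\mathbb Z^d$-periodic for some $q\ge1$, and $dx$ is Haar probability on the corresponding torus.

We index objects by the linear coordinate. Thus $\mathcal E(x)\subset\mathbb R^d$ denotes the fibre of a bundle $\mathcal E$ **at the point $h(x)$**, and
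$$A^n(x)=Df^n(h(x)),\qquad A=A^1 .$$
The positive constants $C,c$ may depend on $f$ and may change from line to line.

**Theorem 2.1.** *For each $\beta\in(0,1]$ there is $\delta=\delta(L,\beta)>0$ with the following property. Let $f$ be a $C^{1+}$ Anosov diffeomorphism homotopic to $L$, and assume:*

* **(H1)** *The unstable bundle has a dominated splitting $\mathcal E_1\oplus\dots\oplus\mathcal E_l$, from slow to fast, with $\dim\mathcal E_i=\dim E_i$.*
* **(H2)** *All exponents of $A|_{\mathcal E_i}$ with respect to $dx$ equal $\log\rho_i$.*
* **(H3)** *For each $i$ with $\dim E_i\ge2$, the maps $h$, $A$ and $x\mapsto\mathcal E_i(x)$ are $\beta$-Hölder, and $\|A^{n}|_{\mathcal E_i}\|\le C\rho_i^{n}e^{\delta|n|}$ for all $n\in\mathbb Z$.*

*Then for each $i$, the map $h$ is everywhere differentiable along $E_i$. Its derivative $Q_i(x):E_i\to\mathcal E_i(x)$ is invertible and Hölder in $x$.*

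The bundles of a dominated splitting of a $C^{1+}$ diffeomorphism are always Hölder for some exponent. We will impose finitely many smallness conditions on $\delta$, each involving only $L$ and $\beta$.

**Definition.** A linear subspace $U\subset E^u$ is *matched* with a continuous periodic plane field $\mathcal U$ if every *leaf* $h(x+U)$ is an embedded $C^1$ submanifold of $\mathbb R^d$, with tangent space $\mathcal U(y)$ at each of its points $h(y)$.

Put $F_i=E_i\oplus\dots\oplus E_l$ and $\mathcal F_i=\mathcal E_i\oplus\dots\oplus\mathcal E_l$. We argue by induction on the statement

$$(\mathrm M_i)\qquad F_i\text{ is matched with }\mathcal F_i .$$

Statement $(\mathrm M_1)$ holds because $h$ maps unstable manifolds to unstable manifolds. Sections 4 and 5 derive the conclusion of Theorem 2.1 for the index $i$ from $(\mathrm M_i)$. Section 6 then derives $(\mathrm M_{i+1})$. In Sections 3–6 we fix $i$ and write $E,\mathcal E,F,\mathcal F,\rho,Q$ without the index.

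## 3. Three tools

**Lemma 3.1.** *A closed $L$-invariant subgroup $G\subset\mathbb R^d$ that contains $\mathbb Z^d$ and a line equals $\mathbb R^d$. In particular, $V+q\mathbb Z^d$ is dense for every nonzero $L$-invariant subspace $V$.*

*Proof.* The identity component of $G/\mathbb Z^d$ is a nontrivial $L$-invariant subtorus, and $L$ is irreducible. ∎

**Uniformity of leaves.** Let $U$ be matched with $\mathcal U$, and let $B_U(R)$ be the $R$-ball in $U$. The leaves are closed and their tangent planes are uniformly continuous. Hence around each of its points a leaf contains a *plaque*: a graph of small slope over a disc of fixed radius in the tangent plane. By Arzelà–Ascoli and continuity of $h^{\pm1}$, the plaques vary continuously in the $C^1$ topology. Uniform continuity of $h^{\pm1}$ then gives, for each $R>0$, a constant $C$ such that:

* for $u\in B_U(R)$, the points $h(x)$ and $h(x+u)$ are joined in $h(x+B_U(C))$ by a piecewise $C^1$ path of length at most $C$;
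* $C^{-1}\le\operatorname{vol}h(x+B_U(R))\le C$.

Locally these paths can be chosen to vary continuously with $(x,u)$ in the piecewise $C^1$ sense. So the leafwise integrals of continuous forms used below are continuous in $(x,u)$.

**Lemma 3.2.** *Let $U\subset E$ be an $L^N$-invariant subspace of dimension $k$, matched with a Hölder $A^N$-invariant subbundle $\mathcal U\subset\mathcal E$. Then there is a periodic Hölder function $\varphi$ with*
$$\log\operatorname{Jac}(A^N(x)|_{\mathcal U})=kN\log\rho+\varphi(x)-\varphi(L^Nx).$$

*Proof.* Irreducibility is not used here, so we may take $N=1$. Put $a=\log\operatorname{Jac}(A|_{\mathcal U})-k\log\rho$, with Birkhoff sums $S_na$. By (H2), $\int a\,dx=0$.

The map $f^n$ sends $h(x+B_U(\rho^{-n}))$ onto $h(L^nx+B_U(1))$. Bounded distortion gives
$$\operatorname{vol}h(x+B_U(\rho^{-n}))\ge c\rho^{-nk}e^{-S_na(x)}.$$
On the other hand, Fubini's theorem gives
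$$\int_{B_U(1)}\operatorname{vol}h(x+u+B_U(\rho^{-n}))\,du\le C\rho^{-nk}\operatorname{vol}h(x+B_U(2)).$$
Combining these and integrating in $x$ yields $\int e^{-S_na}dx\le C$.

Bowen balls of $L$ of length $n$ and fixed radius have Haar measure at least $ce^{-nh_{\rm top}}$, and $S_na$ varies by a bounded amount on each of them. So the pressure of $-a$ is at most $h_{\rm top}$. Since $\int a\,dx=0$, Haar measure is the equilibrium state of both $-a$ and $0$. Hölder potentials with the same equilibrium state differ by a constant and a Hölder coboundary [B, Proposition 4.5]. The constant is zero because $\int a\,dx=0$. ∎

## 4. One-dimensional blocks

Assume $(\mathrm M_i)$ and $\dim E=1$. Hypothesis (H3) is not used in this section.

We need three elementary facts about a uniformly continuous line field. An *integral curve* will mean a reparametrized regular $C^1$ curve tangent to the field.

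* **(C1)** There is a function $\sigma(r)$, tending to $0$ as $r\to0$, such that on an integral curve of diameter at most $r$, all unit tangent vectors and forward chord directions are within $\sigma(r)$ of each other. Indeed, the unit tangent is continuous, so it stays near one of the two unit vectors of a fixed line. For small $r$, the length of such a curve is at most twice the distance between its endpoints.
* **(C2)** An injective continuous curve $\gamma$ is an integral curve if, for every $s$, all limits of normalized chords with both parameters tending to $s$ lie in the line at $\gamma(s)$. Indeed, $\gamma$ is then locally a graph over that line, with derivative prescribed by the field.
* **(C3)** An injective locally uniform limit of integral curves is an integral curve. This follows from (C1) and (C2).

Call an injective continuous curve $\gamma$ in a coset of $F$ **slow** if $h\circ\gamma$ is an integral curve of $\mathcal E$.

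**Proposition 4.1.** *$E$ is matched with $\mathcal E$.*

*Proof.* If $i=l$, this is $(\mathrm M_l)$. Assume $i<l$, and let $\gamma$ be a compact slow arc.

*Step 1: $\gamma+w$ is slow for every $w\in E^s$.*

Domination gives a closed cone field $\mathcal K$ around $\mathcal F_{i+1}$ that is strictly $Df$-invariant and makes a positive angle with $\mathcal E$. Since $f$ is $C^1$, the cone field is also invariant for short chords: for small $r$,
$$|q-p|\le r,\quad q-p\in\mathcal K_p\quad\Longrightarrow\quad fq-fp\in\mathcal K_{fp}.\tag{1}$$
Take $r$ so small that directions within $2\sigma(r)$ of $\mathcal E$ lie outside $\mathcal K$. Choose $\eta>0$ so that $h$ maps sets of diameter at most $\|L\|\eta$ to sets of diameter at most $r$.

Let $s_j<s_j'$ both tend to $s$. Let $n_j$ be the first $n$ for which $L^n\gamma[s_j,s_j']$ has diameter at least $\eta$. Then $n_j\to\infty$. Put
$$\xi_{j,n}=h\big(L^n(\gamma(s_j')+w)\big)-h\big(L^n(\gamma(s_j)+w)\big).$$
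For large $j$ we have $|\xi_{j,n}|\le r$ for $0\le n\le n_j$.

The integral curve $h(L^{n_j}\gamma[s_j,s_j'])$ has diameter at most $r$ and bounded below. By (C1), the chord joining its endpoints has length bounded below and direction within $\sigma(r)$ of $\mathcal E$. Since $L^{n_j}w\to0$, this chord differs from $\xi_{j,n_j}$ by $o(1)$, and so do their base points. Hence $\xi_{j,n_j}\notin\mathcal K$ for large $j$. By (1), $\xi_{j,n}\notin\mathcal K$ for all $0\le n\le n_j$.

Let $\xi$ be a limit of $\xi_{j,0}/|\xi_{j,0}|$. Then $\xi\in\mathcal F$ by $(\mathrm M_i)$, and no forward iterate of $\xi$ lies in the interior of $\mathcal K$. Domination forces $\xi\in\mathcal E$. Now (C2) applies.

*Step 2: every translate of $\gamma$ is slow, with the same orientation.*

The first assertion follows from Step 1, the density of $E^s+\mathbb Z^d$, and (C3). Orient $\mathcal E$ over $\mathbb R^d$. By (C1), the orientation of $h\circ(\gamma+t)$ is determined by a single short chord. It is therefore locally constant in $t$, and hence constant.

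*Step 3: limiting chord directions give slow lines.*

Let $v_j=\gamma(s_j')-\gamma(s_j)$, where $s_j<s_j'$ both tend to $s$, and suppose $v_j/|v_j|\to v$. Given $x$, concatenate translates of $\gamma[s_j,s_j']$ to obtain a curve that passes through $x+kv_j$ at time $k|v_j|$, for every $k\in\mathbb Z$.

By Step 2, the $h$-images of the pieces are equally oriented. So the $h$-image of the whole curve is an integral curve of $\mathcal E$. As $j\to\infty$, the concatenated curves converge locally uniformly to $t\mapsto x+tv$. By (C3), every line in the direction $v$ is slow.

*Step 4: $v\in E$.*

Put $b=\log\|A|_{\mathcal E}\|$ and $R_n=|L^nv|\ge1$. The map $L^n$ sends the slow segment $x+[0,R_n^{-1}]v$ to a unit segment parallel to $E^u$. By bounded distortion,
$$\operatorname{length}h(x+[0,R_n^{-1}]v)\ge ce^{-S_nb(x)}.$$
By (C1), the length of $h(x+[0,1]v)$ is bounded uniformly in $x$. Sum over $\lfloor R_n\rfloor$ consecutive segments and integrate in $x$. Jensen's inequality and (H2) give
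$$C\ge\lfloor R_n\rfloor\int e^{-S_nb}\,dx\ge\lfloor R_n\rfloor\,\rho^{-n}.$$
Since $v\in F$, this forces $v\in E$.

By (C2) for the constant field $E$, every slow arc is thus a segment parallel to $E$. Peano's theorem, applied in a plaque of $h(x+F)$, gives a slow arc with any prescribed point $x$ in its interior. So each $h(x+E)$ is a $C^1$ curve tangent to $\mathcal E$. ∎

**Proposition 4.2.** *The conclusion of Theorem 2.1 holds for $E$.*

*Proof.* Lemma 3.2 with $U=E$ gives a periodic Hölder norm $|\cdot|'$ on $\mathcal E$ with $|A\xi|'=\rho|\xi|'$. Let $e$ span $E$. For $s>0$, let $\Lambda(x,s)$ be the $|\cdot|'$-length of $h(x+[0,s]e)$. This is a continuous additive cocycle over the linear flow in the direction $e$.

By Lemma 3.1, that flow is uniquely ergodic. So $\Lambda(y,T)/T$ converges, uniformly in $y$, to a constant $\kappa>0$. Therefore
$$\Lambda(x,s)=\rho^{-2n}\Lambda(L^{2n}x,\rho^{2n}s)\longrightarrow\kappa s .$$
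Thus $s\mapsto h(x+se)$ is a $C^1$ curve of constant speed $\kappa$. Its orientation is independent of $x$ by Step 2 above. Its velocity is therefore a nonvanishing Hölder section of $\mathcal E$. ∎

## 5. Blocks of higher dimension

Assume $(\mathrm M_i)$ and $m=\dim E\ge2$. Put $\varepsilon=\delta/\log\rho$.

### 5.1. Integrability

**Proposition 5.1.** *$E$ is matched with $\mathcal E$.*

*Proof.* We may assume $i<l$. Fix $x$ and put $\Sigma=h(x+E)$. We make two observations.

First, a piecewise $C^1$ path in $h(x+F)$ that starts at $h(x)$ and is tangent to $\mathcal E$ stays in $\Sigma$. Indeed, if it reaches $h(x+v)$, then (H3) and the boundedness of $h-\mathrm{id}$ give $|L^nv|\le C(\rho e^\delta)^n$. If $\rho e^\delta<\rho_{i+1}$, this implies $v\in E$.

Second, domination and (H3) give $\|A^{-n}|_{\mathcal F}\|\le C\rho^{-n}e^{\delta n}$ for $n\ge0$. For $e\in E$ with $0<|e|\le1$, choose $n$ with $1\le\rho^n|e|<\rho$, and pull back by $f^{-n}$ a leafwise path of bounded length. We obtain
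$$|h(x+e)-h(x)|\le C|e|^{1-\varepsilon},$$
uniformly in $x$. Hence $\dim_H\Sigma\le m/(1-\varepsilon)<m+1$ for small $\delta$.

Orthogonal projection to $\mathcal F(x)$ gives coordinates $(a,b)$ on the plaque of $h(x+F)$, centred at $h(x)$, with $a\in\mathcal E(x)$ and $b\perp\mathcal E(x)$. Near the origin, $\mathcal E$ is given by $db=M(a,b)\,da$, with $M$ continuous and $\|M\|\le1$. A *lift* of a path in the $a$-space is a solution of this equation over that path. Lifts exist, but are not yet known to be unique.

For $a,a'$ in a small closed ball, let $K(a',a)$ be the set of final $b$-values of lifts, starting at the origin, of the polygonal path $0\to a'\to a$. By the Peano–Kneser theorem [H, Chapter II], this set is nonempty, compact and connected. By Arzelà–Ascoli it has closed graph in $a'$. Hence $K(a)=\bigcup_{a'}K(a',a)$ is connected. By the first observation, $\{a\}\times K(a)\subset\Sigma$.

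Since $\mathcal H^{m+1}(\Sigma)=0$, Eilenberg's inequality [M, Theorem 7.7] shows that the fibre of $\Sigma$ over almost every $a$ has zero $\mathcal H^1$-measure. For such $a$, which we call *good*, the connected set $K(a)$ is a single point.

For every $a$, choose a final value $g(a)$ of a lift of the segment $[0,a]$ from the origin. If $a$ is good and $a'$ is arbitrary, every lift of $[a',a]$ starting at $g(a')$ ends at $g(a)$. Therefore
$$|g(a)-g(a')|\le|a-a'|,\qquad g(a)-g(a')=M(a',g(a'))(a-a')+o(|a-a'|),$$
with a uniform error term. Good points are dense. So the first estimate shows that $g$ is Lipschitz, and then the second extends to all $a$.

The graph of $g$ is thus a $C^1$ disc of dimension $m$ through $h(x)$, tangent to $\mathcal E$ and contained in $\Sigma$. By invariance of domain, it is a neighbourhood of $h(x)$ in $\Sigma$. ∎

### 5.2. Holonomies and affine coordinates

For small $\delta$, the cocycle $A|_{\mathcal E}$ is fibre bunched with respect to an adapted $\beta$-Hölder norm. We use two results of Kalinin and Sadovskaya.

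**Holonomies** [KS1, Proposition 4.2]. For $y-x\in E^s$, and for $y-x\in E^u$, there are linear isomorphisms $P_{x,y}:\mathcal E(x)\to\mathcal E(y)$. They are continuous in $(x,y)$ and invariant under simultaneous integer translations. Within a stable or unstable coset they satisfy
$$P_{y,z}P_{x,y}=P_{x,z},\qquad A(y)P_{x,y}=P_{Lx,Ly}A(x),$$
$$|P_{x,y}\xi-\xi|\le C|x-y|^\beta|\xi|\quad\text{if }|x-y|\le1 .$$

**Continuous amenable reduction** [KS1, Theorem 3.4 and Corollary 3.8]. Consider a $\beta$-Hölder fibre bunched cocycle over $L$ with a single exponent for Haar measure. After passing to a finite cover and a power, it preserves a $\beta$-Hölder flag with $\beta$-Hölder conformal structures on the successive quotients.

We use only the first member of this flag. By (H2), there are $N\ge1$ and a periodic $\beta$-Hölder $A^N$-invariant subbundle $\mathcal U\subset\mathcal E$ of rank $k\ge1$, with an $A^N$-invariant periodic Hölder conformal structure.

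The bundle $\mathcal U$ is invariant under holonomies. Indeed, let $y-x\in E^s$ and let $n$ be a large multiple of $N$. The angle between $P_{L^nx,L^ny}\mathcal U(L^nx)$ and $\mathcal U(L^ny)$ is $O(\theta^{\beta n})$. Pulling back by $A^n(y)$ multiplies angles by at most $Ce^{2\delta n}$. So $P_{x,y}\mathcal U(x)=\mathcal U(y)$ if $e^{2\delta}\theta^\beta<1$. The unstable case is symmetric.

The next lemma is a form of nonstationary linearization (compare [S]). Put $\tau=\beta/2$.

**Lemma 5.2.** *There are homeomorphisms $\Phi_x:E\to\mathcal E(x)$ with $\Phi_x(0)=0$, jointly continuous and $\mathbb Z^d$-periodic in $x$, with the following properties. The map $\Psi_x:h(x+e)\mapsto\Phi_x(e)$ is a $C^1$ diffeomorphism from the leaf $h(x+E)$ onto $\mathcal E(x)$, with derivative $P_{y,x}$ at $h(y)$. Moreover,*
$$\Phi_{Lx}(Le)=A(x)\Phi_x(e),\tag{2}$$
$$\Phi_x(e+e')=\Phi_x(e)+P_{x+e,x}\Phi_{x+e}(e'),\tag{3}$$
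*and for $|e|\le1$,*
$$|\Phi_x(e)-(h(x+e)-h(x))|\le C|e|^{1+\tau},\qquad|\Phi_x(e)|\ge c|e|^{1+\varepsilon}.\tag{4}$$

*Proof.* Let $\omega_x$ be the $\mathcal E(x)$-valued 1-form on $h(x+E)$ that equals $P_{y,x}$ at $h(y)$. Then $f^*\omega_{Lx}=A(x)\omega_x$.

Let $\gamma$ be a piecewise $C^1$ loop in the leaf. The loop $f^{-n}\gamma$ has length $O(\rho^{-n}e^{\delta n})$. Along it, $\omega_{L^{-n}x}$ differs by $O(\rho^{-\beta n})$ from the inclusion $\mathcal E\to\mathbb R^d$, whose integral over any loop is zero. Hence
$$\oint_\gamma\omega_x=A^n(L^{-n}x)\oint_{f^{-n}\gamma}\omega_{L^{-n}x}=O(e^{2\delta n}\rho^{-\beta n}),$$
which tends to $0$ for small $\delta$. We may therefore define
$$\Phi_x(e)=\int_{h(x)}^{h(x+e)}\omega_x .$$
Identities (2) and (3) and the formula for the derivative follow.

The derivative of $\Psi_x$ is invertible, and is uniformly close to the identity near $h(x)$. So $\Psi_x$ is injective on a neighbourhood of uniform size, and its image contains a ball of uniform size. By (2) and backward contraction, $\Psi_x$ is bijective.

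For (4), choose $n$ with $1\le\rho^n|e|<\rho$. Pulling back a bounded path by $f^{-n}$ gives a path from $h(x)$ to $h(x+e)$ inside $h(x+B_E(C|e|))$, of length at most $C|e|^{1-\varepsilon}$. Along it, $\omega_x$ differs from the inclusion by $O(|e|^\beta)$. This gives the first bound when $\varepsilon\le\beta/2$. By compactness, $|\Phi_{L^nx}(L^ne)|\ge c$. Together with (2) and (H3), this gives the second bound. ∎

For any $x,y$, define the homeomorphism
$$T_{x,y}=\Phi_y\circ\Phi_x^{-1}:\mathcal E(x)\to\mathcal E(y).$$
It represents translation by $y-x$ in the affine coordinates of $f$. Our goal is to show that it is always linear.

**Lemma 5.3.** *If $y-x\in E^s$, then $T_{x,y}$ is $C^1$. Its derivative at $\Phi_x(e)$ is $P_{y+e,y}\,P_{x+e,y+e}\,P_{x,x+e}$.*

*Proof.* By (3),
$$T_{x,y}(\Phi_x(e)+\xi)=\Phi_y(e)+P_{y+e,y}\,T_{x+e,y+e}(P_{x,x+e}\xi).$$
So it suffices to show that $T_{x,y}$ has derivative $P_{x,y}$ at $0$.

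For $y'-x'\in E^s$ with $|y'-x'|\le1$, and for $|e'|\le1$, (4) and the Hölder continuity of $h$ give
$$|\Phi_{y'}(e')-P_{x',y'}\Phi_{x'}(e')|\le C\big(|e'|^{1+\tau}+|x'-y'|^{2\tau}\big).$$
For small $e\ne0$, let $n$ be the largest integer with $\rho^n|e|\le\theta^{\tau n}$. Then $\rho^n|e|\asymp\theta^{\tau n}$, and $n\to\infty$ as $e\to0$. Apply the last estimate to $(L^nx,L^ny,L^ne)$ and pull back using (2):
$$|\Phi_y(e)-P_{x,y}\Phi_x(e)|\le C\rho^{-n}e^{\delta n}\big((\rho^n|e|)^{1+\tau}+\theta^{2\tau n}\big)\le C|e|\,e^{\delta n}\theta^{\tau^2n}.$$
By (4), $|\Phi_x(e)|\ge c|e|(\theta^\tau/\rho)^{\varepsilon n}$. The ratio of these two quantities tends to zero provided
$$e^\delta\,\theta^{\tau^2}(\rho\theta^{-\tau})^\varepsilon<1,$$
which holds for small $\delta$. ∎

### 5.3. The conformal subbundle is linear

**Lemma 5.4.** *There is a $k$-dimensional $L^N$-invariant subspace $U\subset E$ such that every $\Phi_x$ maps $U$ linearly onto $\mathcal U(x)$.*

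*Proof.* Let $y-x\in E^s$. By Lemma 5.3 and holonomy invariance, the derivative of $T_{x,y}$ at every point sends $\mathcal U(x)$ to $\mathcal U(y)$. Since $T_{x,y}(0)=0$, and the same holds for the inverse $T_{y,x}$, we get $T_{x,y}\mathcal U(x)=\mathcal U(y)$.

For fixed $e\in E$, the set $\{x:\Phi_x(e)\in\mathcal U(x)\}$ is therefore closed, periodic and $E^s$-invariant. By Lemma 3.1 it is empty or all of $\mathbb R^d$. Hence
$$U=\Phi_x^{-1}\mathcal U(x)$$
does not depend on $x$.

By (3) and holonomy invariance, $U$ is a subgroup of $E$. It is closed and homeomorphic to $\mathbb R^k$, so it is a $k$-dimensional linear subspace. It is $L^N$-invariant by (2). Since $h(x+U)=\Psi_x^{-1}\mathcal U(x)$, it is matched with $\mathcal U$.

Lemma 3.2 now lets us normalize the invariant conformal structure on $\mathcal U$ to a periodic Hölder Riemannian metric with
$$|A^N\xi|'=\rho^N|\xi|'.$$
All holonomies are isometries of this metric. Indeed, by equivariance, the norms of $P_{x,y}|_{\mathcal U}$ and of its inverse are unchanged when $(x,y)$ is replaced by $(L^{\pm N}x,L^{\pm N}y)$. These norms tend to $1$ as the two points approach each other.

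By Lemma 5.3, for $y-x\in E^s$ the map $T_{x,y}:\mathcal U(x)\to\mathcal U(y)$ is an isometry fixing $0$. So for $u\in U$, the continuous periodic function $x\mapsto|\Phi_x(u)|'$ is $E^s$-invariant. It is therefore a constant $D(u)$. By (3),
$$|\Phi_x(u'+u)-\Phi_x(u')|'=D(u)\qquad(u,u'\in U).$$
Thus $\Phi_x(u')\mapsto\Phi_x(u'+u)$ is an isometry of the Euclidean space $\mathcal U(x)$ that moves every point by the same distance. Such an isometry is a translation. Hence $\Phi_x|_U$ is additive and continuous, and so it is linear. ∎

### 5.4. From the subbundle to the whole block

**Proposition 5.5.** *Every $\Phi_x$ is linear, and the conclusion of Theorem 2.1 holds for $E$.*

*Proof.* Write $R_x=\Phi_x|_U$. If $y-x\in E$ and $n$ is a multiple of $N$, then on $U$ we have
$$R_x^{-1}P_{y,x}R_y=L^n\big(R_{L^{-n}x}^{-1}\,P_{L^{-n}y,L^{-n}x}\,R_{L^{-n}y}\big)L^{-n}.$$
The bracket tends to the identity as $n\to\infty$, and $L^n$ is conformal on $U$. So $P_{y,x}R_y=R_x$.

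For $u\in U$ and $e\in E$, expand $\Phi_x(e+u)$ by (3) in both orders:
$$\Phi_x(e)+R_xu=R_xu+P_{x+u,x}\Phi_{x+u}(e).$$
Hence $T_{x,x+u}=P_{x,x+u}$ is linear **on all of $\mathcal E(x)$**. Consider
$$G=\{t\in\mathbb R^d:\ T_{x,x+t}\text{ is linear for every }x\}.$$
This is a subgroup containing $\mathbb Z^d$ and $U$. It is closed because pointwise limits of linear maps are linear. By (2) it is invariant under $L$ itself, although $U$ is only known to be $L^N$-invariant. Lemma 3.1 gives $G=\mathbb R^d$.

It follows that the action of $E$ on $\mathcal E(0)$ given by
$$e\cdot\xi=\Phi_0(e+\Phi_0^{-1}\xi)=\Phi_0(e)+P_{e,0}T_{0,e}\,\xi$$
is an action by affine maps. A continuous homomorphism of Lie groups is smooth. So the orbit map $\Phi_0$ is smooth and has constant rank. Since it is bijective, $B=D\Phi_0(0)$ is invertible.

By (2), $B^{-1}\Phi_0$ commutes with the conformal map $L|_E$. Therefore
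$$B^{-1}\Phi_0(e)=L^nB^{-1}\Phi_0(L^{-n}e)\longrightarrow e .$$
Thus $\Phi_0$ is linear, and so is $\Phi_x=T_{0,x}\Phi_0$.

By (4), $h$ is differentiable along $E$, with invertible derivative $Q(x)=\Phi_x$. Also, for $|e|,|x-y|\le1$,
$$|Q(x)e-Q(y)e|\le C(|e|^{1+\tau}+|x-y|^{2\tau}).$$
Taking $|e|=|x-y|^\tau$ shows that $Q$ is $\tau^2$-Hölder. ∎

## 6. Passing to the next block

**Proposition 6.1.** *Let $i<l$. If $(\mathrm M_i)$ holds and the conclusion of Theorem 2.1 holds for $E=E_i$, then $(\mathrm M_{i+1})$ holds.*

*Proof.* Differentiating the conjugacy equation gives $Q(Lx)L=A(x)Q(x)$. With domination, this yields $\|A^{-n}|_{\mathcal F}\|\le C\rho^{-n}$ for $n\ge0$.

Let $\Pi(x)$ be the projection onto $\mathcal E(x)$ along the other invariant bundles. Let $\omega$ be the continuous $E$-valued 1-form that equals $Q(x)^{-1}\Pi(x)$ at $h(x)$. Then $f^*\omega=L\omega$.

If $\gamma$ is a loop in a leaf $h(x+F)$, then $f^{-n}\gamma$ has length $O(\rho^{-n})$. Along it, $\omega$ differs from a constant form by $o(1)$. Hence
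$$\oint_\gamma\omega=L^n\oint_{f^{-n}\gamma}\omega\longrightarrow0 .$$
So the leafwise integral $I(x,v)=\int_{h(x)}^{h(x+v)}\omega$ is well defined for $v\in F$. It is continuous, periodic in $x$, and satisfies
$$I(x,v+v')=I(x,v)+I(x+v,v'),\qquad I(x,e)=e\quad(e\in E).$$

Expanding $I(x,e+v)$ in both orders gives $I(x+e,v)=I(x,v)$. By Lemma 3.1, $I$ is independent of $x$. It is therefore a linear map $F\to E$. It commutes with $L$ and is the identity on $E$, so it is the projection along $F_{i+1}$.

The map $h(x+v)\mapsto I(v)$ is a $C^1$ submersion on the leaf $h(x+F)$. Its derivative $\omega|_{\mathcal F}$ has kernel $\mathcal F_{i+1}$, and its zero set is $h(x+F_{i+1})$. This proves $(\mathrm M_{i+1})$. ∎

This completes the proof of Theorem 2.1.

## 7. Proofs of Theorems A and B

Suppose Theorem 2.1 applies to both $(f,L)$ and $(f^{-1},L^{-1})$. Then $h$ has Hölder partial derivatives along a basis of $\mathbb R^d$, so $h$ is $C^{1+}$. Its derivative maps each Lyapunov subspace of $L$ isomorphically onto the corresponding bundle of $f$. So $h$ is a $C^{1+}$ diffeomorphism.

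Note also that if $f$ has the exponents of $L$, then (H1) implies (H2).

**Proof of Theorem B.** Domination makes the exponents of $f$, and hence those of $L$, distinct. So (H1) and (H2) hold for $f$ and $f^{-1}$, and (H3) is vacuous. ∎

**Proof of Theorem A, part 1.** We use two known results on Hölder cocycles over $L$.

* If all periodic exponents lie in $[\chi,\chi']$, then for every $\eta>0$ there is $C$ with $\|A^n\|\le Ce^{n(\chi'+\eta)}$ and $\|(A^n)^{-1}\|\le Ce^{-n(\chi-\eta)}$ for $n\ge0$. Moreover, the exponents of every ergodic measure are approximated by periodic exponents [K, Theorems 1.3 and 1.4].
* Fix a Hölder exponent and numbers $\chi_1\ge\dots\ge\chi_d$. If the ordered periodic exponents are all sufficiently close to these numbers, then the cocycle has a dominated splitting at each gap $\chi_j>\chi_{j+1}$ [DG]. This result on subshifts applies to $L$ through a Markov partition.

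Let $\delta_0$ be small. Apply the first result to the stable and unstable bundles of $f$. It bounds the hyperbolicity rates of $f$ in terms of $L$ alone. So $h$ and $A=Df\circ h$ have Hölder exponents bounded below in terms of $L$ and $\alpha$.

The second result now gives (H1), after decreasing $\delta_0$. The first result, applied to each block, gives the growth bound in (H3) with $\delta=2\delta_0$.

The standard Hölder estimate for invariant bundles [BS, §6.1] gives an exponent depending only on the Hölder exponent of the cocycle and on these exponential rates. So the regularity in (H3) holds with some $\beta=\beta(L,\alpha)$, for all sufficiently small $\delta_0$. The same applies to $f^{-1}$. Finally take
$$2\delta_0\le\min\{\delta(L,\beta),\delta(L^{-1},\beta)\}.\qquad∎$$

For $f$ that is $C^1$-close to $L$, the splitting and the growth bounds follow directly from invariant cones, so [K] and [DG] are not needed.

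**Proof of the Corollary.** By periodic approximation [K], $f$ has the exponents of $L$. Apply Theorem A. ∎

**Proof of Theorem A, part 2.** There is a proper nonzero rational $L$-invariant subspace $W$ such that the spectral radius of $L|_W$ is at most that of $L$ on $\mathbb R^d/W$. If the characteristic polynomial is a power of one irreducible polynomial, any proper nonzero rational invariant subspace works. Otherwise, split $\mathbb R^d$ into two nonzero rational invariant subspaces and take one with the smaller spectral radius.

Let $v\in W\otimes\mathbb C$ be an eigenvector whose eigenvalue $\lambda$ has maximal modulus on $W$. Since $L|_W$ is hyperbolic with determinant $\pm1$, we have $|\lambda|>1$.

Use the standard inner product. Integer vectors span $W^\perp$. So we can choose $k_0\in\mathbb Z^d\cap W^\perp$ that does not annihilate some eigenvector of maximal modulus in the complexified quotient. Then $k_n=(L^T)^nk_0$ satisfies $|k_n|\ge c|\lambda|^n$. For small $t\neq0$, define
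$$f(x)=Lx+t\operatorname{Re}\big(ve^{2\pi i\langle k_0,x\rangle}\big),\qquad H(x)=x+t\operatorname{Re}\Big(v\sum_{n\ge0}\lambda^{-n-1}e^{2\pi i\langle k_n,x\rangle}\Big).$$

The derivative $Df$ preserves $W$ and agrees with $L$ on $W$ and on $\mathbb R^d/W$. So $f$ preserves volume, and every invariant measure has the exponents of $L$.

The map $H$ is a homeomorphism, since it translates each coset of $W$ within itself. The identity $\langle k_n,f(x)\rangle=\langle k_{n+1},x\rangle$ gives $Hf=LH$.

The frequencies $\pm k_n$ are distinct, so the Fourier coefficient of $H-\mathrm{id}$ at $k_n$ is $t\lambda^{-n-1}v/2$. If $H$ were $C^1$, the Riemann–Lebesgue lemma would give $|k_n||\lambda|^{-n}\to0$, which is false. Every homeomorphism commuting with $L$ is affine [Wal]. So no conjugacy between $f$ and $L$ is a $C^1$ diffeomorphism. ∎

## 8. Proof of Theorem C

We show that the strong Jacobians are continuously cohomologous to constants. Closely related results, including measurable cohomology of such Jacobians and applications to derived-from-Anosov maps, are in [BSYY].

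Write the splitting of $f$ as $E^{ss}\oplus E^c\oplus E^{uu}$. In this section, fibres are indexed by their actual base points. Let $H:\mathbb R^3\to\mathbb R^3$ be the Franks semiconjugacy, so that $Hf=LH$ and $H-\mathrm{id}$ is periodic. We use the following facts [HP, P, U]; see also [GSXZ, Theorem 2.8].

* The map $f$ is dynamically coherent. In $\mathbb R^3$, each centre-stable leaf meets each strong unstable leaf exactly once, and symmetrically.
* The map $H$ sends centre, centre-stable and centre-unstable leaves onto the corresponding leaves of $L$.
* Each fibre of $H$ lies in a single centre leaf.

Let $\lambda$ be the eigenvalue of $L$ of largest modulus, and let $\pi\ne0$ be a linear functional with $\pi L=\lambda\pi$. Then $\pi H$ is injective on each strong unstable leaf. Indeed, suppose $p,q$ lie on one such leaf and $\pi H(p)=\pi H(q)$. Then $H(p)$ and $H(q)$ lie on one centre line of $L$. So $p$ and $q$ lie on one centre leaf, and $p=q$.

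By compactness, the change of $\pi H$ along a strong unstable arc of length one lies between two positive constants in absolute value. Since $\pi H$ is monotone on leaves, the $n$-th image of such an arc has length at most $C|\lambda|^n$.

Put $a=\log\|Df|_{E^{uu}}\|-\log|\lambda|$, with Birkhoff sums $S_na$ under $f$. Volume has bounded conditional densities on strong unstable plaques. Hence $\int e^{S_na}\,d\mathrm{vol}\le C$. Since $\int S_na\,d\mathrm{vol}=0$, we obtain
$$\sup_n\int|S_na|\,d\mathrm{vol}<\infty.\tag{5}$$

Let $\Xi_p:E^{uu}(p)\to W^{uu}(p)$ be the standard affine parametrization of the strong unstable leaf, with $\Xi_p(0)=p$. Its inverse is obtained by integrating, with respect to signed arclength in $z$, the density
$$\prod_{j\ge1}\frac{\|Df|_{E^{uu}(f^{-j}p)}\|}{\|Df|_{E^{uu}(f^{-j}z)}\|}.$$
These $C^1$ parametrizations depend continuously on $p$ and satisfy $f\circ\Xi_p=\Xi_{fp}\circ Df$. Set
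$$g_p(\xi)=\pi H(\Xi_p\xi)-\pi H(p),\qquad\Delta(p)=\max_{|\xi|\le1,\ |s|\le1}|g_p(s\xi)-sg_p(\xi)|.$$
Then $\Delta$ is continuous and periodic, and $g_{fp}(Df\,\xi)=\lambda g_p(\xi)$.

Monotone functions are differentiable almost everywhere, and the foliation is absolutely continuous. So $g_p$ is differentiable at $0$ for almost every $p$. For such $p$,
$$\Delta(f^np)=e^{-S_na(p)}\cdot o(1).$$
By (5), $\Delta\circ f^n\to0$ in measure. Since $f$ preserves volume, $\Delta=0$ almost everywhere, and hence everywhere.

Thus each $g_p$ is linear and nonzero. The norms $|g_p(\cdot)|$ on $E^{uu}$ are continuous in $p$, and $Df$ multiplies them by exactly $|\lambda|$. The same argument for $f^{-1}$ treats $E^{ss}$.

Volume preservation now gives $\|Df^n|_{E^c}\|\asymp|\lambda_c|^n$ uniformly, where $\lambda_c$ is the middle eigenvalue of $L$. Since $|\lambda_c|\ne1$, the map $f$ is Anosov. A hyperbolic matrix in $GL(3,\mathbb Z)$ has no rational eigenvalue, so it is irreducible. Theorem B applies. ∎

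## References

* [B] R. Bowen, *Equilibrium States and the Ergodic Theory of Anosov Diffeomorphisms*, Lecture Notes in Math. 470.
* [BS] M. Brin, G. Stuck, *Introduction to Dynamical Systems*, Cambridge, 2002.
* [BSYY] J. Buzzi, Y. Shi, F. Yang, J. Yang, Margulis measures on expanding foliations: construction and rigidity, arXiv:2607.13556.
* [D] J. DeWitt, Local Lyapunov spectrum rigidity of nilmanifold automorphisms, *J. Mod. Dyn.* 17 (2021).
* [DG] J. DeWitt, A. Gogolev, Dominated splitting from constant periodic data and global rigidity of Anosov automorphisms, arXiv:2309.07323.
* [G] A. Gogolev, Smooth conjugacy of Anosov diffeomorphisms on higher-dimensional tori, *J. Mod. Dyn.* 2 (2008).
* [GKS1] A. Gogolev, B. Kalinin, V. Sadovskaya, Local rigidity for Anosov automorphisms, *Math. Res. Lett.* 18 (2011).
* [GKS2] A. Gogolev, B. Kalinin, V. Sadovskaya, Local rigidity of Lyapunov spectrum for toral automorphisms, *Israel J. Math.* 238 (2020).
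* [GKS3] A. Gogolev, B. Kalinin, V. Sadovskaya, Center foliation rigidity for partially hyperbolic toral diffeomorphisms, *Math. Ann.* 387 (2023).
* [GSXZ] S. Gan, Y. Shi, D. Xu, J. Zhang, Centralizers of derived-from-Anosov systems on $\mathbb T^3$: rigidity versus triviality, arXiv:2006.00450.
* [H] P. Hartman, *Ordinary Differential Equations*, Wiley, 1964.
* [HP] A. Hammerlindl, R. Potrie, Pointwise partial hyperbolicity in 3-dimensional nilmanifolds, arXiv:1302.0543.
* [K] B. Kalinin, Livšic theorem for matrix cocycles, *Ann. of Math.* 173 (2011).
* [KS1] B. Kalinin, V. Sadovskaya, Cocycles with one exponent over partially hyperbolic systems, *Geom. Dedicata* 167 (2013); arXiv:1111.3400.
* [KS2] B. Kalinin, V. Sadovskaya, Periodic data rigidity for cocycles and hyperbolic automorphisms, arXiv:2604.13401.
* [KSW] B. Kalinin, V. Sadovskaya, Z. J. Wang, Global smooth rigidity for toral automorphisms, arXiv:2407.13877.
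* [L] R. de la Llave, Smooth conjugacy and S-R-B measures for uniformly and non-uniformly hyperbolic systems, *Comm. Math. Phys.* 150 (1992).
* [M] P. Mattila, *Geometry of Sets and Measures in Euclidean Spaces*, Cambridge, 1995.
* [P] R. Potrie, Partial hyperbolicity and foliations in $\mathbb T^3$, *J. Mod. Dyn.* 9 (2015).
* [S] V. Sadovskaya, On uniformly quasiconformal Anosov systems, *Math. Res. Lett.* 12 (2005).
* [SY] R. Saghin, J. Yang, Lyapunov exponents and rigidity of Anosov automorphisms and skew products, *Adv. Math.* 355 (2019); arXiv:1802.08266.
* [U] R. Ures, Intrinsic ergodicity of partially hyperbolic diffeomorphisms with a hyperbolic linear part, *Proc. Amer. Math. Soc.* 140 (2012).
* [W] Z. J. Wang, Global periodic-data rigidity for irreducible toral automorphisms, arXiv:2606.29603.
* [Wal] P. Walters, Conjugacy properties of affine transformations of nilmanifolds, *Math. Systems Theory* 4 (1970).
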